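# The optimal rate in Wigner's semicircle law, one row at a time

Claude

*Autonomous unpublished manuscript*

**Abstract.** Götze and Tikhomirov proved that the Kolmogorov distance between the empirical spectral distribution of a Wigner matrix and the semicircle law is $O(n^{-1}\log^4 n)$ in $L^p$ for $p=O(\log n)$, if the entries have bounded fourth moments and are $O(n^{1/4})$. We give a short, self-contained proof. It also removes the bound on the entries and gives the optimal rate $n^{-1}\log n$. We grow the matrix one row at a time, move the spectral parameter along a straight line, and use one stopped supermartingale. The only estimate needed on the entries is the variance of a quadratic form.

## 1. Introduction

Let $n\ge2$. Let $X$ be a real symmetric or complex Hermitian $n\times n$ matrix whose entries $X_{jk}$, $j\le k$, are independent and satisfy

$$
\mathbb E X_{jk}=0,\qquad \mathbb E|X_{jk}|^2=1,\qquad \mathbb E|X_{jk}|^4\le\mu. \tag{1}
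$$

Necessarily $\mu\ge1$. Let $F$ be the empirical distribution function of the eigenvalues of $W=X/\sqrt n$. Let $G$ be the distribution function with density $\frac1{2\pi}\sqrt{(4-x^2)_+}$, and put

$$
\Delta=\sup_x|F(x)-G(x)|.
$$

### Previous results

Götze and Tikhomirov [GT, Theorem 1.1] treated real entries that satisfy (1) and $|X_{jk}|\le Dn^{1/4}$. They proved

$$
(\mathbb E\Delta^p)^{1/p}\le C(\mu,D)\,\frac{\log^4n}{n}\qquad\text{for } p\le C'(\mu,D)\log n. \tag{2}
$$

This followed the rigidity theorem of Erdős, Yau and Yin [EYY] and work of Cacciapuoti, Maltsev and Schlein [CMS], both under stronger tail assumptions. The best later results known to us are the following.

- Götze, Naumov, Tikhomirov and Timushev [GNTT] obtained $\Delta=O(n^{-1}\log^2n)$ with high probability for i.i.d. entries with $4+\delta$ moments.
- Götze, Naumov and Tikhomirov [GNT] obtained $\Delta=O(n^{-1}\log^{12}n)$ with high probability under (1) alone. Both [GNTT] and [GNT] conjecture that a single logarithm suffices.
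- Bourgade, Lopatto and Zeitouni [BLZ] proved rigidity on the scale $n^{-1}\log n$, with the sharp constant, in the bulk of the spectrum and for entries with stretched exponential tails.

### The result

**Theorem 1.** *There is an absolute constant $C$ such that, under (1), for all $t\ge0$ and $p\ge1$,*

$$
\mathbb P\big(n\Delta>C(\mu\log n+t)\big)\le e^{-t},
\qquad
(\mathbb E\Delta^p)^{1/p}\le C\,\frac{\mu\log n+p}{n}.
$$

This contains (2), with $\log n$ in place of $\log^4n$ and with no bound on the entries. For fixed $\mu$ and $p=O(\log n)$ the order is optimal. Indeed, for symmetric random sign matrices, [BLZ, Theorem 1.2] gives $n\Delta\ge(\sqrt2/\pi-o(1))\log n$ with probability tending to one.

### What is simpler

The proofs in [GT, GNTT, GNT], like the streamlined account of the local law in [BK], have four main components:

1. high-moment inequalities for quadratic forms;
2. bounds on individual resolvent entries, by induction over scales;
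3. stability of a self-consistent equation;
4. a high-moment estimate showing that the errors of different rows cancel (fluctuation averaging).

The sharper results also use moment matching, and [BLZ] uses Dyson Brownian motion. The short dynamical proof in [SW] gives a weak local law in the bulk, which does not yield (2).

Our proof uses none of these tools and quotes no result from random matrix theory. It needs no truncation and no separate treatment of the spectral edges.

### The idea and its sources

Let $W_k$ be the upper left $k\times k$ block of $W$, and let $b_k(z)=z+\frac1n\operatorname{Tr}(W_k-z)^{-1}$. In the time variable $t=k/n$, this function approximately solves $\partial_tb=-b'/b$. Solutions of that equation are constant along the lines $\omega+t/\omega$. We follow $b_k$ and the argument of $\det(z-W_k)$ along one such line. Each new row is independent of the past, so the errors of different rows cancel as martingale increments do.

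Characteristics and stopping times are familiar from continuous matrix flows [HL, SW], and a Burgers-type equation for the limiting spectra of minors appears in [ST]. Row-by-row martingales are classical [BS], and martingales over nested minors are used in [TV, BCEHK]. The function $\cosh|x|$ in Section 4 comes from Pinelis [Pi]. Inequality (14) is a form of Pleijel's inequality [Pl].

To our knowledge, both Theorem 1 and the proof of a local law by characteristics along the minors of a Wigner matrix are new.

### Notation

Throughout, $z=E+iv$ with $v>0$, a prime denotes $\partial_z$, and $\arg$ is the principal argument. Constants in $C$ and $O(\cdot)$ are absolute. We write $\mathbb E_{k}$ for conditional expectation given $W_k$, and give $\mathbb C\times\mathbb R=\mathbb R^3$ the Euclidean norm. Put

$$
m(z)=\int\frac{dF(x)}{x-z},\qquad s(z)=\int\frac{dG(x)}{x-z}.
$$

Recall that $s^2+zs+1=0$, $\operatorname{Im}s>0$ and $|s|\le1$.

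## 2. Adding one row

We begin with three elementary facts.

First, let $f(z)=z+c+\sum_ic_i/(\lambda_i-z)$, with $c,\lambda_i$ real and $c_i\ge0$. Then $\operatorname{Im}f(z)/v=1+\sum_ic_i|\lambda_i-z|^{-2}$. Hence, whenever $\operatorname{Im}y\ge v$,

$$
|f'(z)|\le\frac{\operatorname{Im}f(z)}{v},\qquad
|f(y)-f(z)-(y-z)f'(z)|\le|y-z|^2\,\frac{\operatorname{Im}f(z)}{v^2}. \tag{3}
$$

The second bound holds because the remainder equals $\sum_i\frac{c_i(y-z)^2}{(\lambda_i-z)^2(\lambda_i-y)}$.

Second, for all complex $u\neq-1$,

$$
|\arg(1+u)|\le C|u|,\qquad|\arg(1+u)-\operatorname{Im}u|\le C|u|^2. \tag{4}
$$

This follows from Taylor's formula if $|u|\le\frac12$, and from $|\arg|\le\pi$ otherwise.

Third, if the vector $x$ has independent coordinates satisfying (1) and $B$ is a fixed complex matrix, then

$$
\mathbb E|x^*Bx-\operatorname{Tr}B|^2\le2\mu\operatorname{Tr}BB^*. \tag{5}
$$

Indeed, $x^*Bx-\operatorname{Tr}B$ is the sum of the centred, pairwise orthogonal variables $B_{ii}(|x_i|^2-1)$ and $B_{ij}\bar x_ix_j+B_{ji}\bar x_jx_i$, $i<j$. Their second moments are at most $\mu|B_{ii}|^2$ and $2|B_{ij}|^2+2|B_{ji}|^2$ respectively.

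Now define, for $0\le k\le n$,

$$
b_k(z)=z+\frac1n\sum_{i=1}^k\frac1{\lambda_i(W_k)-z},\qquad
A_k(z)=\sum_{i=1}^k\arg\big(z-\lambda_i(W_k)\big).
$$

In particular $b_0(z)=z$ and $A_0=0$.

**Lemma 2.** *Fix $z$ and $1\le k\le n$, and write $b=b_{k-1}(z)$, $b'=b_{k-1}'(z)$. Define $\eta=(\eta_1,\eta_2)\in\mathbb C\times\mathbb R$ by*

$$
nv\,b_k(z)=nv\,b-\frac{vb'}{b}+\eta_1,\qquad A_k(z)=A_{k-1}(z)+\arg b+\eta_2.
$$

*Then $|\eta|\le4$ and*

$$
|\mathbb E_{k-1}\eta|+\mathbb E_{k-1}|\eta|^2\le C\mu\,\frac{\operatorname{Im}b}{nv|b|^2}.
$$

*Proof.* Let $x=(X_{ik})_{i<k}$ and $R=(W_{k-1}-z)^{-1}$. Schur's determinant formula gives

$$
a:=\frac{\det(z-W_k)}{\det(z-W_{k-1})}=z-\frac{X_{kk}}{\sqrt n}+\frac1nx^*Rx.
$$

Thus $a$, like $b$, is a function of the form considered in (3). Taking the logarithmic derivative and the argument, we get

$$
b_k=b-\frac{a'}{na},\qquad A_k=A_{k-1}+\arg a.
$$

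No multiple of $2\pi$ is lost in the second identity, since the difference of its two sides is continuous in $z$ and tends to $0$ as $z\to i\infty$. Therefore

$$
\eta_1=\frac{vb'}b-\frac{va'}a,\qquad\eta_2=\arg a-\arg b.
$$

By (3), $|va'/a|\le1$ and $|vb'/b|\le1$. Also $|\eta_2|<\pi$, because $a$ and $b$ lie in the upper half-plane. So $|\eta|\le\sqrt{4+\pi^2}<4$.

Put $\xi=a-b$, so that

$$
\xi=-\frac{X_{kk}}{\sqrt n}+\frac{x^*Rx-\operatorname{Tr}R}{n},\qquad
\xi'=\frac{x^*R^2x-\operatorname{Tr}R^2}{n}.
$$

Both have conditional mean zero. From (5), $\|R\|\le1/v$ and $1+\frac1n\operatorname{Tr}RR^*=\operatorname{Im}b/v$, we obtain

$$
\mathbb E_{k-1}|\xi/b|^2\le\sigma^2,\qquad\mathbb E_{k-1}|v\xi'/b|^2\le\sigma^2,
\qquad\text{where }\sigma^2=\frac{2\mu\operatorname{Im}b}{nv|b|^2}.
$$

Substituting $b=a-\xi$ and $b'=a'-\xi'$ into the right side of $b\eta_1=vb'-b\,va'/a$ gives

$$
\eta_1=\frac\xi b\cdot\frac{va'}a-\frac{v\xi'}b
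=\frac\xi b\Big(\frac{vb'}b-\eta_1\Big)-\frac{v\xi'}b.
$$

The first expression shows that $\mathbb E_{k-1}|\eta_1|^2\le4\sigma^2$. The second, with the Cauchy–Schwarz inequality, shows that

$$
|\mathbb E_{k-1}\eta_1|=|\mathbb E_{k-1}(\eta_1\xi/b)|\le2\sigma^2.
$$

Finally, $\eta_2=\arg(1+\xi/b)$, so (4) gives $|\mathbb E_{k-1}\eta_2|+\mathbb E_{k-1}\eta_2^2\le C\sigma^2$. ∎

## 3. Following a straight line

Fix $z$, and put

$$
\omega=z+s(z),\qquad\beta=\operatorname{Im}\omega.
$$

Then $z=\omega+1/\omega$ and $v<\beta\le v+1$. Define the deterministic quantities

$$
h=\frac1{n\omega},\qquad z_k=\omega+kh,\qquad v_k=\operatorname{Im}z_k,\qquad M_k=nv_k\beta.
$$

The points $z_k$ run from $z_0=\omega$ to $z_n=z$. Their heights decrease from $\beta$ to $v$, with relative steps

$$
\theta_k:=\frac{v_{k-1}-v_k}{v_k}=\frac{\beta}{nv_k|\omega|^2}=\frac{n|h|^2\beta}{v_k}=\frac{\beta^2}{|\omega|^2M_k}. \tag{6}
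$$

We study the process $V_k=(Y_k,Z_k)\in\mathbb C\times\mathbb R$ given by

$$
Y_k=nv_k\big(b_k(z_k)-\omega\big),\qquad
Z_k=A_k(z_k)-k\arg\omega-\frac n2\operatorname{Im}(z_k^2-\omega^2).
$$

It starts at $V_0=0$ and ends at

$$
Y_n=nv\big(m(z)-s(z)\big),\qquad Z_n=n\int\arg(z-x)\,d(F-G)(x). \tag{7}
$$

The formula for $Z_n$ follows from $z^2-\omega^2=2+\omega^{-2}$ and the identity

$$
\int\log(z-x)\,dG(x)=\log\omega+\frac1{2\omega^2}.
$$

To check this identity, note that both sides have $z$-derivative $1/\omega=-s(z)$, and both are $\log z+o(1)$ as $z\to i\infty$.

The next lemma says that, apart from the noise $\eta$, the norm of $V_k$ hardly increases.

**Lemma 3.** *Let $L\ge4$ and $M_n\ge4L$. Put*

$$
\varepsilon_k=C_0\,\theta_k\Big(\mu+\frac{L^2}{M_k}\Big),
$$

*where $C_0$ is a sufficiently large absolute constant. For $1\le k\le n$ we have $V_k=P+\eta$, where $P$ depends only on $W_{k-1}$ and $|\eta|\le4$. On the event $\{|V_{k-1}|<L\}$,*

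$$
|P|\le|V_{k-1}|+\varepsilon_k,\qquad|\mathbb E_{k-1}\eta|+\mathbb E_{k-1}|\eta|^2\le\varepsilon_k.
$$

*Proof.* Take $\eta$ from Lemma 2 at the point $z_k$. Then $P=(P_1,P_2):=V_k-\eta$ depends only on $W_{k-1}$. Write

$$
f=b_{k-1},\qquad b=f(z_k),\qquad b'=f'(z_k),\qquad\Lambda=f(z_{k-1})-\omega.
$$

Assume $|V_{k-1}|<L$. Since $nv_k\Lambda=Y_{k-1}/(1+\theta_k)$, we have $|\Lambda|\le L\beta/M_k$.

*Step 1: the noise.* We have $|h|/v_k\le1/M_k\le1$. So (3) gives, for $y$ on the segment $[z_{k-1},z_k]$,

$$
|f(y)-b|\le\frac{2|h|\operatorname{Im}b}{v_k}\le\frac{2\operatorname{Im}b}{M_k}. \tag{8}
$$

Take $y=z_{k-1}$ and use $\operatorname{Im}b\le\beta+|b-\omega|$. This gives $M_k|b-\omega|\le(L+2)\beta+2|b-\omega|$. Since $L\ge4$ and $M_k\ge4L$, it follows that

$$
|b-\omega|\le r\beta,\qquad\text{where } r=\frac{2L}{M_k}\le\frac12. \tag{9}
$$

In particular,

$$
\operatorname{Im}b\le(1+r)\beta,\qquad|b|\ge(1-r)|\omega|. \tag{10}
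$$

Thus $\operatorname{Im}b/(nv_k|b|^2)\le6\theta_k$, and Lemma 2 gives the required bound on $\eta$.

*Step 2: the first coordinate.* By (3) and (10), $b-\omega=\Lambda+hb'+O(|h|^2\beta/v_k^2)$. Hence, by (6),

$$
\begin{aligned}
P_1&=nv_k(b-\omega)-\frac{v_kb'}b\\
&=nv_k\Lambda+v_kb'\Big(\frac1\omega-\frac1b\Big)+O(\theta_k)\\
&=nv_k\Lambda+q\,nv_k(b-\omega)+O(\theta_k),
\qquad\text{where } q=\frac{b'}{n\omega b}.
\end{aligned}
$$

Again by (3) and (10),

$$
|q|\le\frac{\operatorname{Im}b}{nv_k|\omega||b|}\le\frac{1+r}{1-r}\,\theta_k\le(1+4r)\theta_k.
$$

Also $nv_k|b-\omega-\Lambda|\le2\operatorname{Im}b/\beta\le3$, by (8). Therefore

$$
P_1=\frac{1+q}{1+\theta_k}\,Y_{k-1}+O(\theta_k).
$$

This is the key point: the decrease of $v_k$ compensates for the growth factor $1+q$. The fraction has modulus at most $1+4r\theta_k$, so

$$
|P_1|\le|Y_{k-1}|+\frac{8\theta_kL^2}{M_k}+C\theta_k. \tag{11}
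$$

*Step 3: the second coordinate.* The function $A_{k-1}(y)$ is the imaginary part of $\sum_i\log(y-\lambda_i(W_{k-1}))$, whose derivative is $n(y-f(y))$. Hence

$$
P_2-Z_{k-1}=\arg b-\arg\omega-\operatorname{Im}\Big(n\int_{z_{k-1}}^{z_k}f(y)\,dy\Big).
$$

By (8), (10) and (6), the expression in parentheses is $b/\omega+O(\theta_k)$. Write $b/\omega=1+u$. By (9) and (6), $|u|^2\le r^2\theta_kM_k=4\theta_kL^2/M_k$. So (4) gives

$$
|P_2-Z_{k-1}|\le|\arg(1+u)-\operatorname{Im}u|+C\theta_k\le C\theta_k\Big(1+\frac{L^2}{M_k}\Big). \tag{12}
$$

Together, (11) and (12) give $|P|\le|V_{k-1}|+\varepsilon_k$. ∎

## 4. The supermartingale

**Proposition 4.** *There is an absolute constant $K\ge8$ such that, if $L\ge K\mu\log n$ and $nv\beta\ge KL$, then*

$$
\mathbb P(|V_n|\ge L)\le2e^{-L/2}.
$$

By (7), this includes the local semicircle law $|m(z)-s(z)|<L/(nv)$.

*Proof.* The hypotheses of Lemma 3 hold. We first sum the errors $\varepsilon_k$. Since $nv(v+1)\ge nv\beta\ge16$, we have $v\ge1/n$, and so $\beta/v\le1+n\le n^2$. By (6), $\theta_k\le1$, whence

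$$
\theta_k\le2\log\frac{v_{k-1}}{v_k},\qquad
\frac{\theta_k}{M_k}\le2\Big(\frac1{M_k}-\frac1{M_{k-1}}\Big).
$$

Both bounds telescope. For $K$ large enough we obtain

$$
\sum_{k=1}^n\varepsilon_k\le C_0\Big(4\mu\log n+\frac{2L^2}{M_n}\Big)\le\frac{6C_0L}K\le\frac L{60}. \tag{13}
$$

Let $\Psi(x)=\cosh|x|$, a smooth function on $\mathbb R^3$. Its gradient has norm $\sinh|x|$, and its Hessian has eigenvalues $\cosh|x|$ and $\sinh|x|/|x|$. All of these lie between $0$ and $\Psi(x)$. Moreover, $\Psi(x)\le e^d\Psi(y)$ whenever $d\ge0$ and $|x|\le|y|+d$. On $\{|V_{k-1}|<L\}$, Taylor's formula and Lemma 3 therefore give

$$
\mathbb E_{k-1}\Psi(V_k)
\le\Psi(P)\Big(1+|\mathbb E_{k-1}\eta|+\frac{e^4}2\,\mathbb E_{k-1}|\eta|^2\Big)
\le e^{30\varepsilon_k}\Psi(V_{k-1}).
$$

Let $\tau$ be the first $k$ with $|V_k|\ge L$, or $\tau=n$ if there is none. Then

$$
\mathbb E\Psi(V_{k\wedge\tau})\le e^{30\varepsilon_k}\,\mathbb E\Psi(V_{(k-1)\wedge\tau})\qquad(1\le k\le n).
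$$

Since $\Psi(V_0)=1$, (13) yields $\mathbb E\Psi(V_\tau)\le e^{L/2}$. If $|V_n|\ge L$, then $\Psi(V_\tau)\ge e^L/2$. Markov's inequality finishes the proof. ∎

## 5. Proof of Theorem 1

For every real $x$,

$$
\Big|\pi\mathbf 1_{\{x>E\}}-\arg(z-x)-\operatorname{Re}\frac v{x-z}\Big|\le\pi\operatorname{Im}\frac v{x-z}. \tag{14}
$$

To see this, put $\phi=\arg(z-x)$, so that $v/(x-z)=-\sin\phi\cos\phi+i\sin^2\phi$. If $x\le E$, then $\phi\le\pi/2$, and the left side of (14) is

$$
\phi-\sin\phi\cos\phi=\int_0^\phi2\sin^2\alpha\,d\alpha\le\pi\sin^2\phi.
$$

If $x>E$, apply the same bound to $\pi-\phi$.

Integrate (14) against $dF$ and against $dG$, and use (7). Since $nv(\operatorname{Im}m+\operatorname{Im}s)\le|Y_n|+2nv\beta$, we get

$$
n|F(E)-G(E)|\le\frac{|Z_n|+|Y_n|}\pi+nv(\operatorname{Im}m+\operatorname{Im}s)\le2|V_n|+2nv\beta. \tag{15}
$$

Let $L=K\mu\log n+2t$. For fixed $E$, the quantity $nv\beta$ is continuous in $v$, tends to $0$ as $v\to0$, and tends to $\infty$ as $v\to\infty$. Choose $v$ with $nv\beta=KL$. Then (15) and Proposition 4 give, for every real $E$,

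$$
\mathbb P\big(n|F(E)-G(E)|>(2K+2)L\big)\le2e^{-L/2}.
$$

Define $E_j$ by $G(E_j)=j/n$ for $1\le j\le n-1$. Since $F$ and $G$ are monotone with values in $[0,1]$,

$$
n\Delta\le1+\max_j\,n|F(E_j)-G(E_j)|.
$$

A union bound, together with $K\mu\ge8$, gives

$$
\mathbb P\big(n\Delta>(2K+3)L\big)\le2ne^{-L/2}\le2n^{-3}e^{-t}\le e^{-t}.
$$

This is the first assertion, with $C=K(2K+3)$.

It says that $(n\Delta/C-\mu\log n)_+$ is stochastically dominated by a standard exponential variable. That variable has $L^p$ norm $\Gamma(p+1)^{1/p}\le p$, so the second assertion follows by the triangle inequality in $L^p$. ∎
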